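\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[text={6.45in,8.95in}]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1. }\em}{\par\medskip}

\newcommand{\Pclass}{\mathsf{P}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\SUBEXP}{\mathsf{SUBEXP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\eps}{\varepsilon}

\title{MAJORITY-SAT in Linear Time up to Inverse-Ackermann Width,\\ and No Further}
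\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Akmal and Williams showed that, for constants $k$ and $\rho$, one can decide in linear time whether a $k$-CNF $\varphi$ is satisfied by at least a $\rho$-fraction of all assignments. Their hidden constant is a tower of exponentials already for $k=3$, and they asked whether it can be made polynomial in $1/\rho$.

We determine the dependence on both parameters. Let $A_1,A_2,A_3,\dots$ be the Ackermann hierarchy: doubling, exponential, tower, and so on. Suppose that $2^u\rho$ lies in $(1/2,1]$ and has denominator at most $2^\ell$, and put $B_k(u,\ell)=A_{k-1}^{(u)}(A_{k-2}^{(\ell)}(\ell))$, where superscripts denote iteration. For all $k\ge4$ we solve the problem in deterministic time $O(|\varphi|+B_k(u,\ell+c))$, with absolute constants. Unless $\Pclass=\PP$, no algorithm runs in time polynomial in $|\varphi|$ and $B_k(u,\ell-2)$. For $k=3$ and $\rho\le 1/2$ the same upper bound holds, and we show that no elementary dependence on $1/\rho$ is possible unless $\Pclass=\PP$.

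It follows that Majority-SAT on $n$ variables is solvable in linear time for clause width $\alpha(n)-1$ and is $\PP$-complete for clause width $\alpha(n)+1$, where $\alpha$ is the inverse Ackermann function. Behind these results is an unconditional theorem: over thresholds $\rho$ of the above form, the smallest distance by which the satisfaction probability of a $k$-CNF can fall short of $\rho$ lies between $2^{-B_k(u,\ell+c)}$ and $2^{-B_k(u,\ell)}$.
\end{abstract}

\section{Introduction}

Counting the satisfying assignments of a formula is $\#\Pclass$-complete, even for 2-CNFs~\cite{Val79}. Write $\Pr[\varphi]$ for the probability that a uniformly random assignment satisfies $\varphi$. The basic decision version of counting is MAJORITY-SAT, which asks whether $\Pr[\varphi]\ge1/2$. On general CNFs it is $\PP$-complete~\cite{Gil77,Sim75}.

Akmal and Williams~\cite{AW21} discovered that the problem becomes easy when the clauses are short. Their main theorem concerns \emph{Threshold SAT}: given a $k$-CNF $\varphi$, is $\Pr[\varphi]\ge\rho$? They give a deterministic linear-time algorithm for every constant $k$ and every constant rational $\rho$. Tantau~\cite{Tan22} then found a structural explanation. Immediately below every threshold there is a \emph{gap}, an interval that contains the satisfaction probability of no $k$-CNF, and so a good enough approximation of $\Pr[\varphi]$ answers the exact question.

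These results treat $k$ and $\rho$ as constants, and they do not say how far the easy range extends. For $k=2$, time $\poly(1/\rho)\cdot|\varphi|$ suffices. For $k=3$, the bound in \cite{AW21} is $|\varphi|$ times a tower of exponentials of height about $\log(1/\rho)$, and for larger $k$ no explicit bound is given there. On the other side, the hardness results we know of need clauses of unbounded width, or thresholds that are exponentially small in the number of variables~\cite{AW21,BDK07}. Akmal and Williams~\cite[Section~8]{AW21} ask whether the dependence on $\rho$ can be improved, perhaps to $\poly(1/\rho)$, or whether there is a barrier.

\subsection{Our Results}

We locate the boundary of the easy range, in $k$ and $\rho$ simultaneously. Write $f^{(r)}$ for the $r$-fold iterate of $f$, and define functions on the nonnegative integers by
\[A_1(x)=2x,\qquad A_{j+1}(x)=A_j^{(x)}(1).\]
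Thus $A_2(x)=2^x$, and $A_3(x)$ is a tower of $x$ twos. Let $u\ge0$ and $\ell\ge1$ be integers. A rational $\rho\in(0,1]$ has \emph{type $(u,\ell)$} if $2^u\rho$ lies in $(1/2,1]$ and has denominator at most $2^\ell$. So $u=\lfloor\log_2(1/\rho)\rfloor$ measures the size of $\rho$, and $\ell$ its precision. For $k\ge3$, put
\[B_k(u,\ell)=A_{k-1}^{(u)}\Bigl(A_{k-2}^{(\ell)}(\ell)\Bigr).\]
For example, $B_3(u,\ell)$ is a tower of $u$ twos with $\ell2^\ell$ on top.

\begin{theorem}\label{thm:main}
There are an absolute constant $c$ and a deterministic algorithm that, given $k\ge3$, a rational $\rho$ of type $(u,\ell)$ and a $k$-CNF $\varphi$, decides whether $\Pr[\varphi]\ge\rho$ in time
\[O\bigl(|\varphi|+B_k(u,\ell+c)\bigr),\]
provided that $k\ge4$ or $u\ge1$. For $k=3$ and $u=0$ the time is $O(|\varphi|)+2^{O(\ell)}$. The implied constants are absolute.
\end{theorem}

The coefficient of $|\varphi|$ does not depend on $k$ or $\rho$. The additive term is enormous, but it is the right one. The hardest thresholds of type $(u,\ell)$ include
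\[\rho_{u,\ell}=2^{-u}\cdot\frac{2^{\ell-1}}{2^\ell-1}.\]
Below, $\SUBEXP=\bigcap_{\eps>0}\mathsf{DTIME}(2^{n^\eps})$.

\begin{theorem}\label{thm:optimal}
Fix $k$ and $u$, and consider deciding whether $\Pr[\varphi]\ge\rho_{u,\ell}$, given $\ell$ and a $k$-CNF $\varphi$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $k\ge4$, this cannot be done in time $\poly(|\varphi|,B_k(u,\ell-2))$ for all $\ell\ge3$, unless $\Pclass=\PP$.
\item If $k=3$ and $u\ge1$, it cannot be done in time $\poly(|\varphi|,B_3(u-1,\ell-1))$ for all $\ell\ge2$, unless $\Pclass=\PP$.
\item If $k=3$, $u\ge2$ and $\PP\not\subseteq\SUBEXP$, there is a constant $c'$, independent of $u$, such that it cannot be done in time $B_3(u,\ell-c')\cdot\poly(|\varphi|)$ for all $\ell>c'$.
\end{enumerate}
\end{theorem}

So for every $k\ge4$ and every $u$, Theorem~\ref{thm:main} is optimal up to an additive constant in $\ell$. The hypothesis $\Pclass\ne\PP$ cannot be weakened, since otherwise the problem is in polynomial time for all parameters. For $k=3$ the last exponential in our running time comes from exhaustive search, and showing that it is needed takes a stronger hypothesis. Remark~\ref{rem:small-u} treats $k=3$ with $u\le1$.

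\paragraph{The Dependence on $1/\rho$.} For powers of two the answer is simpler.

\begin{theorem}\label{thm:powers}
There is an absolute constant $c$ such that, for all $k\ge3$ and $u\ge1$, one can decide whether a $k$-CNF $\varphi$ has $\Pr[\varphi]\ge2^{-u}$ in time $O(|\varphi|+A_k(u+c))$. Unless $\Pclass=\PP$, there is no $k\ge 3$ for which this can be done in time $\poly(|\varphi|,A_k(u-1))$ for all $u\ge 1$.
\end{theorem}

This answers the question of Akmal and Williams. Unless $\Pclass=\PP$, even for 3-CNFs the dependence on $1/\rho$ cannot be polynomial, or bounded by any tower of fixed height.

\paragraph{MAJORITY-SAT With Growing Width.} Let $\alpha(n)=\min\{k\ge1:A_k(k)\ge n\}$.

\begin{theorem}\label{thm:majority}
On formulas with $n$ variables, MAJORITY-SAT is solvable in deterministic linear time if all clauses have width at most $\alpha(n)-1$, and is $\PP$-complete if they have width at most $\alpha(n)+1$.
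\end{theorem}

The one remaining width, $\alpha(n)$, is unlikely to belong to either side (Remark~\ref{rem:middle}).

\paragraph{The Size of the Gaps.} Following \cite{Tan22}, for $\rho>0$ define
\[\gamma_k(\rho)=\inf\{\rho-\Pr[\varphi]:\ \varphi\text{ is a $k$-CNF with }\Pr[\varphi]<\rho\}.\]
All the results above come from the two halves of the following theorem, which needs no complexity assumption.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c$ such that the following hold for all $k\ge3$, $u\ge0$ and $\ell\ge1$.
\begin{enumerate}[label=(\alph*),nosep]
\item Every $\rho$ of type $(u,\ell)$ has $\gamma_k(\rho)\ge2^{-B_k(u,\ell+c)}$.
\item $\gamma_k(\rho_{u,\ell})\le2^{-B_k(u,\ell)}$.
\end{enumerate}
\end{theorem}

Along the way we show that deciding whether a 2-CNF has at least $2^t$ satisfying assignments is $\PP$-complete (Corollary~\ref{cor:2cnf}), as suspected in \cite[Section~7.1]{AW21}.

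\subsection{Intuition}

\paragraph{Why Gaps Are Small.} A \emph{star} $(x\vee y_1)\wedge\dots\wedge(x\vee y_d)$ has probability $(1+2^{-d})/2$. If we take disjoint stars with $d=1,2,4,\dots,2^t$, the product telescopes to $2^{-t}(1-2^{-2^{t+1}})$. So a 2-CNF can miss the threshold $2^{-t}$ by a doubly exponentially small amount.

With one more literal per clause we can also \emph{add} the probabilities of $m$ formulas, at the price of scaling by $2^{-m}$. This lets us correct errors. If the sum so far falls short of the target by $2^{-s}$, we add a 2-CNF whose probability is just below $2^{-s}$, and the shortfall drops to about $2^{-2^s}$. For instance, three stars have probability $\frac34\cdot\frac58\cdot\frac{17}{32}=\frac{255}{1024}$, and this gives a 3-CNF with probability
\[\frac14\Bigl(1+\frac34+\frac{255}{1024}\Bigr)=\frac12-2^{-12}.\]
At threshold $2^{-u}$ we can afford $u+1$ corrections, which produces a tower. Using these 3-CNFs as the corrections in a 4-CNF iterates the tower function, and so on. Once the shortfall is $2^{-N}$, we may instead add an arbitrary 2-CNF $F$. The result reaches the threshold exactly when $\Pr[F]\ge2^{-N}$, and that question is $\PP$-hard.

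\paragraph{Why They Are No Smaller.} Suppose $\Pr[\varphi]<\rho$. We maintain a small formula $\psi$ that implies $\varphi$ and consists of subclauses of $\varphi$. Since $\psi$ has few variables, $\Pr[\psi]$ is visibly below $\rho$. Either $\Pr[\varphi]$ is close to $\Pr[\psi]$, and we have found a gap, or some clause of $\psi$ is often false when $\varphi$ is true. In the second case that clause can be replaced by boundedly many wider ones. Clauses cannot grow beyond width $k$, so the process ends, and each width costs one level of the Ackermann hierarchy. For the sharp bound we must count the narrowest clauses almost exactly. In effect there are $u$ clauses of width one, each costing an application of $A_{k-1}$, and $\ell+1$ of width two, each costing an application of $A_{k-2}$.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and discusses related work. Section~\ref{sec:2cnf} bounds the gaps of 2-CNFs, and Section~\ref{sec:gaps} proves Theorem~\ref{thm:gap}(a). Section~\ref{sec:algorithm} gives the algorithms. Section~\ref{sec:construction} constructs the formulas for Theorem~\ref{thm:gap}(b), and Section~\ref{sec:hardness} turns them into reductions. Section~\ref{sec:conclusion} lists open problems.

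\section{Preliminaries}\label{sec:prelim}

\noindent{\bf CNF Formulas.} A \emph{clause} is a set of literals on distinct variables, and its \emph{width} is its size. A $k$-CNF is a finite collection of clauses of width at most $k$. The empty clause is false, and $\bot$ is the formula consisting of it. The size $|\varphi|$ is the number of clauses plus the sum of their widths. The variables of an input formula are numbered $1,\dots,n$ and all of them occur, so $n\le|\varphi|$. We write $\varphi|_\lambda$ for the result of setting the literal $\lambda$ to true. Clauses are \emph{disjoint} if they share no variables.

\smallskip
\noindent{\bf Computation.} Algorithms run on a word RAM whose word length is logarithmic in the time bound. Reductions are polynomial-time many-one reductions.

\begin{definition}[Link and Error]
Let $\varphi$ be a CNF and $C$ a clause. The \emph{link} of $C$ is the formula $\varphi_C=\{D\setminus C: C\subseteq D\in\varphi\}$. The \emph{error} of $C$ is $\err(C)=\Pr[\varphi\wedge\neg C]$. We identify a literal with the corresponding clause of width one.
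\end{definition}

If $\varphi$ is true and $C$ is false, then $\varphi_C$ is true. Hence, for every clause $C$ and every CNF $\psi$,
\begin{equation}\label{eq:err}
\err(C)\le\Pr[\varphi_C]\qquad\text{and}\qquad\Pr[\varphi]\le\Pr[\psi]+\sum_{C\in\psi}\err(C).
\end{equation}
We use two more elementary facts.

\begin{proposition}\label{prop:disjoint}
A $k$-CNF containing $d\ge1$ pairwise disjoint clauses has probability at most $(1-2^{-k})^d<2^{-d/2^k}$. If a CNF has no empty clause, each of its clauses contains a variable of any maximal set of pairwise disjoint clauses.
\end{proposition}

\begin{proof}
Disjoint clauses are independent events, and $(1-2^{-k})^{2^k}<1/2$. The second statement is the definition of maximality.
\end{proof}

\begin{proposition}\label{prop:round}
If $\rho$ has denominator at most $2^a$, $\psi$ has at most $n$ variables, and $\Pr[\psi]<\rho$, then $\rho-\Pr[\psi]\ge2^{-a-n}$.
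\end{proposition}

\begin{proof}
The difference is a positive rational with denominator at most $2^{a+n}$.
\end{proof}

\noindent{\bf The Ackermann Hierarchy.} The next two lemmas are proved in Appendix~\ref{app:ackermann}. We set $B_k(-1,\ell)=\ell$ by convention.

\begin{lemma}\label{lem:A}
Let $j,x\ge1$ and $r\ge0$ be integers.
\begin{enumerate}[label=(\roman*),nosep]
\item $A_j$ is strictly increasing, and $2x\le A_j(x)\le A_{j+1}(x)$. In particular $A_j(x)\ge2^x$ for $j\ge2$.
\item $A_j^{(r)}(A_{j+1}(x))=A_{j+1}(x+r)$.
\item If $j\ge2$, then $A_j(x)^2\le A_j(2x)$. If $j\ge3$, then $2^{A_j(x)}\le A_j(x+1)$.
\item $A_j(4)\ge j+2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:B}
Let $k\ge3$, $u\ge0$ and $\ell\ge1$, and write $B=B_k(u,\ell)$.
\begin{enumerate}[label=(\roman*),nosep]
\item $B_k(u,\ell+1)$ is at least $2B$. It is at least $B^2$ if $u\ge1$, and at least $2^B$ if $k\ge4$.
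\item $B\ge\ell$, and $B\ge k$ if $\ell\ge4$.
\item $A_{k-1}^{(u+1)}(\ell)\le B\le A_{k-2}^{(t)}(\ell)$, where $t=B_k(u-1,\ell)$.
\item $B_k(u-1,1)=A_k(u)$, and $B\le A_k(u+2\ell)$.
\end{enumerate}
\end{lemma}

By part (i), adding a constant to $\ell$ absorbs constant factors. It also absorbs constant powers if $u\ge1$, and any constant number of exponentiations if $k\ge4$.

\subsection{Comparison With Related Work}

The closest works are those of Akmal and Williams~\cite{AW21} and Tantau~\cite{Tan22}. Akmal and Williams introduced the method of replacing large sunflowers by their cores and comparing the resulting error with the binary expansion of $\rho$. Our routine for $k=3$ in Section~\ref{sec:3cnf} is their algorithm with new cutoffs, and our lower bounds show that their tower has the right height.

Tantau proved that $\gamma_k(\rho)>0$ for every real $\rho>0$. He deduced that Threshold SAT is in $\mathsf{AC}^0$ for fixed $k$ and $\rho$, gave kernels for it, and classified its strict version. The plan of combining a gap with an approximation algorithm, which we follow in Section~\ref{sec:algorithm}, is his. He also bounds the gaps from below, and notes that their actual size is unknown. The refinement process in Section~\ref{sec:gaps} is of the same family as the arguments in these two papers. To our knowledge, what is new is the sharp analysis of that process, the matching constructions, and the resulting hardness theorems.

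The use of maximal disjoint sets in approximate counting goes back to Trevisan~\cite{Tre04}, and sunflowers were used to sparsify formulas by Gopalan, Meka and Reingold~\cite{GMR13}. The rule by which our kernel keeps or drops a clause is the streaming rule of Fafianie and Kratsch~\cite{FK14} for Hitting Set. The step count in Lemma~\ref{lem:process} is a simple instance of bounding the length of a controlled descending sequence; see \cite{FFSS11}. The vertex blow-up in Lemma~\ref{lem:graphs} is standard (see, e.g., \cite{Zuc96}), and other reductions from counting to 2-CNFs appear in \cite{Val79,BDGH25}.

\section{Gaps for 2-CNFs}\label{sec:2cnf}

We start with width two. This case shows the main idea, and we will need it for the sharp bound at width three.

\begin{theorem}\label{thm:2gap}
If $\tau\in(0,1]$ has denominator at most $2^\ell$, where $\ell\ge1$, then $\gamma_2(\tau)\ge2^{-O(\ell2^\ell)}$.
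\end{theorem}

\begin{proof}
Let $\varphi$ be a 2-CNF with $\Pr[\varphi]<\tau$. As $\tau\ge2^{-\ell}$, we may assume that $\Pr[\varphi]\ge2^{-\ell-1}\ge2^{-2\ell}$. By Proposition~\ref{prop:disjoint}, there is a set $V$ of at most $16\ell$ variables that meets every clause.

We grow a set of variables $X$, starting from $X=V$, and write $y=|X|+8\ell$. Initially all literals over $V$ are \emph{open}; there are at most $32\ell$ of them. Suppose that some open literal $\lambda$ shares clauses with at most $y$ variables outside $X$. Then we \emph{close} $\lambda$ and add these variables to $X$. We repeat this for as long as possible.

\emph{The gap is at least $2^{-y}$ for the final value of $y$.} Let $\psi$ consist of the clauses of $\varphi$ over $X$, together with the open literals as unit clauses. A clause of $\varphi$ containing a closed literal lies over $X$, and every other clause contains an open literal. So $\psi$ implies $\varphi$, and Proposition~\ref{prop:round} gives $\tau-\Pr[\psi]\ge2^{-|X|-\ell}$. The clauses of $\varphi$ have error zero. The link of an open literal is a 1-CNF on more than $y$ variables, so its error is at most $2^{-y}$. By \eqref{eq:err},
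\[\tau-\Pr[\varphi]\ge2^{-|X|-\ell}-32\ell\cdot2^{-|X|-8\ell}\ge2^{-|X|-\ell-1}\ge2^{-y}.\]

\emph{The final value of $y$ is $O(\ell2^\ell)$.} Suppose that step $i$ closes $\lambda_i$ and adds $d_i$ variables. For each of these variables pick one clause that joins it to $\lambda_i$. Given the values on $V$, the picked clauses all hold with probability $\prod_{i:\lambda_i\text{ false}}2^{-d_i}$. Now average over $V$. A variable with one closed literal contributes a factor $(1+2^{-d})/2$. A variable with two contributes $(2^{-d}+2^{-d'})/2$, which is at most $(1+2^{-d})(1+2^{-d'})/4$. Therefore
\begin{equation}\label{eq:budget}
\prod_i\frac{2}{1+2^{-d_i}}\le\frac1{\Pr[\varphi]}\le2^{\ell+1}.
\end{equation}
Step $i$ multiplies $y$ by $1+d_i/y$. This factor is $1$ if $d_i=0$, at most $5/4$ if $1\le d_i\le2\ell$, and at most $2$ in any case. So it is always at most $(1+4^{-\ell})\cdot2/(1+2^{-d_i})$. Initially $y\le24\ell$, and there are at most $32\ell$ steps. By \eqref{eq:budget}, at the end
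\[y\le24\ell\,(1+4^{-\ell})^{32\ell}\,2^{\ell+1}\le48e^8\cdot\ell2^\ell.\qedhere\]
\end{proof}

\section{Gaps for CNFs of Any Width}\label{sec:gaps}

In this section we prove Theorem~\ref{thm:gap}(a). Throughout, $k\ge3$, $\varphi$ is a $k$-CNF, and
\[K=2k2^k,\qquad L=(k+3)K.\]
Note that $L$ is even, $L\ge6K\ge288$, and $L=2^{O(k)}$.

\subsection{Refining a Cover}

\begin{definition}[Cover]
A \emph{cover} of $\varphi$ is a set $\psi$ of clauses such that every clause of $\varphi$ contains a clause of $\psi$, and every clause of $\psi$ is contained in a clause of $\varphi$.
\end{definition}

A cover implies $\varphi$, so $\Pr[\psi]\le\Pr[\varphi]$. A clause of width $k$ in a cover belongs to $\varphi$, and so has error zero.

\begin{lemma}[Splitting]\label{lem:split}
Let $C$ be a clause of a cover $\psi$, with $\err(C)\ge2^{-h}$ for some $h\ge1$. Then $C$ can be replaced by at most $Kh$ clauses of width $|C|+1$ so that the result is again a cover.
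\end{lemma}

\begin{proof}
By \eqref{eq:err} we have $\Pr[\varphi_C]\ge2^{-h}$, so the link has no empty clause. By Proposition~\ref{prop:disjoint}, some set $V$ of at most $k2^kh$ of its variables meets all its clauses. Replace $C$ by those clauses $C\cup\{\lambda\}$, for $\lambda$ a literal over $V$, that are contained in a clause of $\varphi$. Every clause of $\varphi$ that contains $C$ contains one of them.
\end{proof}

\begin{corollary}\label{cor:two}
Let $g,h\ge1$. If $2^{-g}\le\Pr[\varphi]<1$ and every literal has error at least $2^{-h}$, then $\varphi$ has a cover by at most $K^2gh$ clauses of width two.
\end{corollary}

\begin{proof}
The empty clause by itself is a cover, and its error is $\Pr[\varphi]$. Split it, and then split each of the resulting unit clauses.
\end{proof}

\begin{lemma}\label{lem:process}
Let $M\ge1$ be an integer, let $\rho$ have denominator at most $2^M$, and let $\Pr[\varphi]<\rho$. Suppose $\varphi$ has a cover by at most $M$ clauses, all of width at least two, and at most $r$ of width exactly two. Then $\rho-\Pr[\varphi]\ge2^{-h}$ for each of the following values of $h$:
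\begin{enumerate}[label=(\roman*),nosep]
\item $h=A_{k-1}(LM)$;
\item $h=A_{k-2}^{(r+1)}(LM)$, if $k\ge4$;
\item $h=L^{r+1}M$, if $k=3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a cover $\psi$ and a counter $X\ge M$ such that $\psi$ has at most $X$ clauses. We start with the given cover and $X=M$. While some clause of $\psi$ has error at least $2^{-(k+2)X}$, we split it and multiply $X$ by $L$. The new cover has at most $X+K(k+2)X\le LX$ clauses, as required.

Suppose that the process stops with counter $X$. Then $\psi$ has at most $kX$ variables, so $\rho-\Pr[\psi]\ge2^{-(k+1)X}$ by Proposition~\ref{prop:round}. The errors of its clauses sum to at most $X2^{-(k+2)X}\le2^{-(k+1)X-1}$. By \eqref{eq:err},
\begin{equation}\label{eq:stop}
\rho-\Pr[\varphi]\ge2^{-(k+1)X-1}\ge2^{-LX}.
\end{equation}
It remains to bound the counter. For $1\le d\le k-2$, call a finite, possibly empty, sequence of consecutive steps a \emph{$d$-run} if it splits only clauses of width at least $k-d$. A $d$-run creates no clause of width $k-d$, so it splits only those that were present at its start. We claim that a $d$-run taking the counter from $X$ to $X'$ satisfies
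\begin{equation}\label{eq:run}
L^2X'\le A_{d+1}(LX).
\end{equation}

Clauses of width $k$ are never split, so a $1$-run has at most $X$ steps. Hence $L^2X'\le L^{X+2}X\le(2L^3)^X\le2^{LX}$, which is \eqref{eq:run} for $d=1$.

Now let $d\ge2$, and suppose the run splits $p\le X$ clauses of width $k-d$. These steps cut it into $p+1$ pieces, each a $(d-1)$-run. If a piece takes the counter from $Y$ to $Y'$, then the next piece starts at $LY'$, and $L\cdot LY'\le A_d(LY)$ by induction. Chaining these inequalities gives
\begin{equation}\label{eq:chain}
L^2X'\le A_d^{(p+1)}(LX).
\end{equation}
We have $LX\le A_{d+1}(LX/2)$ and $p+1\le LX/2$. By Lemma~\ref{lem:A}(ii), the right side of \eqref{eq:chain} is at most $A_{d+1}(LX)$. This proves \eqref{eq:run}.

Every initial segment of the process is a $(k-2)$-run. So the process stops, and \eqref{eq:stop} and \eqref{eq:run} give (i). Using \eqref{eq:chain} with $d=k-2$ and $p\le r$ gives (ii). If $k=3$, there are at most $r$ steps in all, which gives (iii).
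\end{proof}

\subsection{Thresholds Above One-Half}

For thresholds above $1/2$, the following fact limits the number of clauses of width two that we must keep.

\begin{lemma}\label{lem:star}
If $\psi$ consists of $m\ge3$ distinct clauses of width exactly two, then $\Pr[\psi]\le\frac12+2^{-m-1}$.
\end{lemma}

\begin{proof}
If some variable occurs with both signs, the two clauses involved already have probability $1/2$. So we may assume that all literals are positive. If the clauses are pairwise disjoint, then $\Pr[\psi]\le(3/4)^3<1/2$. Otherwise some variable $x$ lies in two clauses. If $x$ lies in all of them, then $\Pr[\psi]=\frac12+2^{-m-1}$. If not, conditioning on $x$ gives $\Pr[\psi]\le\frac12\cdot\frac34+\frac12\cdot\frac14=\frac12$.
\end{proof}

\begin{lemma}\label{lem:base}
There is an absolute constant $c_0$ such that every $\sigma$ of type $(0,\ell)$ has $\gamma_k(\sigma)\ge2^{-B_k(0,\ell+c_0)}$.
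\end{lemma}

\begin{proof}
Let $\Pr[\varphi]<\sigma$. Since $\sigma\ge\frac12+2^{-\ell-1}$, we may assume that
\begin{equation}\label{eq:abovehalf}
\Pr[\varphi]>\tfrac12+2^{-\ell-2}.
\end{equation}

{\bf Case 1: $k=3$.} Here $B_3(0,\ell)=\ell2^\ell$, so we need a gap of $2^{-O(\ell2^\ell)}$. If some literal lies in every clause, then $\Pr[\varphi]=(1+\Pr[\varphi'])/2$ for a 2-CNF $\varphi'$, and we apply Theorem~\ref{thm:2gap} with $\tau=2\sigma-1$. Otherwise each literal $\lambda$ is missing from some clause. Then $\Pr[\varphi\wedge\lambda]\le7/16$, and so $\err(\lambda)\ge1/16$. Corollary~\ref{cor:two} gives a cover by at most $4K^2$ clauses of width two. Lemma~\ref{lem:process}(iii), with $r=4K^2$ and $M=4K^2\ell$, gives a gap of $2^{-O(\ell)}$.

{\bf Case 2: $k\ge4$.} By \eqref{eq:abovehalf}, every literal has error at least $2^{-\ell-2}$. So there is a cover by at most $K^2(\ell+2)$ clauses of width two. Call such a clause \emph{light} if its error is below $2^{-2\ell-5}$. If there were $\ell+2$ light clauses, then Lemma~\ref{lem:star} and \eqref{eq:err} would give
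\[\Pr[\varphi]\le\tfrac12+2^{-\ell-3}+(\ell+2)2^{-2\ell-5}\le\tfrac12+2^{-\ell-2},\]
contrary to \eqref{eq:abovehalf}. Split each clause that is not light. The resulting cover has at most $K^3(\ell+2)(2\ell+5)\le L^3\ell^2$ clauses. At most $\ell+1$ of them have width two, and the rest have width three. Lemma~\ref{lem:process}(ii) gives a gap of $2^{-h}$, where $h=A_{k-2}^{(\ell+2)}(L^4\ell^2)$.

Put $y=A_{k-2}(\ell+4)$. By Lemma~\ref{lem:A}, $y\ge\max(k,\ell)$, so $L^4\ell^2\le2^{O(y)}$. Since $A_{k-2}(x)\ge2^x$, this is at most $A_{k-2}^{(a)}(y)$ for an absolute constant $a\ge 1$. Hence $h\le A_{k-2}^{(\ell+a+3)}(\ell+4)\le B_k(0,\ell+a+3)$.
\end{proof}

\subsection{Halving the Threshold}

We reach smaller thresholds one halving at a time. Each halving costs one application of $A_{k-1}$.

\begin{lemma}\label{lem:literal}
Suppose $\gamma_k(2\rho)\ge2^{-h}$ and $\err(\lambda)\le2^{-h-2}$ for a literal $\lambda$. If $\Pr[\varphi|_\lambda]\ge2\rho$, then $\Pr[\varphi]\ge\rho$. Otherwise $\Pr[\varphi]\le\rho-2^{-h-2}$.
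\end{lemma}

\begin{proof}
We have $\Pr[\varphi]=\frac12\Pr[\varphi|_\lambda]+\err(\lambda)$. In the second case $\Pr[\varphi|_\lambda]\le2\rho-2^{-h}$.
\end{proof}

\begin{lemma}\label{lem:halve}
Let $i,h\ge1$ be integers, and let $\rho\in(2^{-i-1},2^{-i}]$ have denominator at most $2^h$. If $\gamma_k(2\rho)\ge2^{-h}$, then $\gamma_k(\rho)\ge2^{-A_{k-1}(L^3(i+1)h)}$.
\end{lemma}

\begin{proof}
Let $\Pr[\varphi]<\rho$. If $\Pr[\varphi]<2^{-i-2}$, the gap is at least $2^{-i-2}$. If some literal has error at most $2^{-h-2}$, the gap is at least $2^{-h-2}$ by Lemma~\ref{lem:literal}. Both bounds are better than claimed. Otherwise Corollary~\ref{cor:two} gives a cover by at most $K^2(i+2)(h+2)\le L^2(i+1)h$ clauses of width two. Apply Lemma~\ref{lem:process}(i) with $M=L^2(i+1)h$.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:gap}(a)}
Every $\rho$ of type $(u,\ell)$ has $\gamma_k(\rho)\ge2^{-B_k(u,\ell+c)}$.
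\end{reminder}

\begin{proof}
Write $\rho=2^{-u}\sigma$, and define
\begin{equation}\label{eq:h}
h_0=B_k(0,\ell+c_0),\qquad h_i=A_{k-1}\bigl(L^3(i+1)h_{i-1}\bigr)\quad(i\ge1).
\end{equation}
By Lemma~\ref{lem:B}(i) and (ii), we can enlarge the absolute constant $c_0$ so that $h_0\ge\max(\ell+1,L^3)$. The sequence is strictly increasing, so $h_{i-1}\ge\ell+i$. The denominator of $2^{-i}\sigma$ is at most $2^{\ell+i}$. Lemmas~\ref{lem:base} and~\ref{lem:halve} therefore give, by induction,
\begin{equation}\label{eq:hgap}
\gamma_k(2^{-i}\sigma)\ge2^{-h_i}\qquad(i\ge0).
\end{equation}

To bound $h_u$, take fourth powers and use Lemma~\ref{lem:A}(iii). First, $h_1^4\le A_{k-1}(8L^3h_0)$. For $i\ge2$ we have $h_{i-1}\ge4L^3$ and $h_{i-1}\ge i+1$, so
\[h_i^4\le A_{k-1}\bigl(4L^3(i+1)h_{i-1}\bigr)\le A_{k-1}(h_{i-1}^4).\]
Hence $h_u\le A_{k-1}^{(u)}(8L^3h_0)$. The argument $8L^3h_0$ is $O(h_0)$ if $k=3$, and is at most $8h_0^2$ if $k\ge4$. By Lemma~\ref{lem:B}(i), it is at most $B_k(0,\ell+c_1)$ for an absolute constant $c_1$. Thus
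\begin{equation}\label{eq:H}
h_u\le B_k(u,\ell+c_1).\qedhere
\end{equation}
\end{proof}

\section{Threshold SAT in Linear Time}\label{sec:algorithm}

\subsection{A Kernel in One Pass}

We first discard almost all clauses while barely changing the probability.

\begin{lemma}\label{lem:kernel}
Given a $k$-CNF $\varphi$ and an integer $H\ge L^3$, one can find in time $O(|\varphi|)+H^{O(k^2)}$ a subformula $\varphi'$ with at most $H^{2k}$ clauses such that $\Pr[\varphi]\le\Pr[\varphi']<\Pr[\varphi]+2^{-H}$.
\end{lemma}

\begin{proof}
Let $q=H^2$. We scan the clauses and keep some of them in a list $\varphi'$, counting repeated clauses with multiplicity. A set $D$ of at most $k$ literals is \emph{saturated} if it is contained in $q^{k-|D|}$ kept clauses. We drop a clause if it contains a saturated set, and keep it otherwise. Then no set $D$ is ever contained in more than $q^{k-|D|}$ kept clauses. Taking $D=\emptyset$ shows that at most $q^k$ clauses are kept.

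Let $D$ be saturated at the end, and consider its link in $\varphi'$, with multiplicity. If the link has an empty clause, as it does when $|D|=k$, then $\Pr[\varphi'\wedge\neg D]=0$. Otherwise it has $q^{k-|D|}$ nonempty clauses, and each literal lies in at most $q^{k-|D|-1}$ of them. Each clause then shares a variable with at most $2kq^{k-|D|-1}$ clauses, itself included. So we can greedily pick at least $q/(2k)$ disjoint clauses, and Proposition~\ref{prop:disjoint} gives $\Pr[\varphi'\wedge\neg D]\le2^{-q/K}$.

An assignment that satisfies $\varphi'$ but not $\varphi$ falsifies a saturated set. Each saturated set lies in a kept clause, so there are at most $(2q)^k$ of them. Therefore
\[\Pr[\varphi']-\Pr[\varphi]\le(2H^2)^k\,2^{-H^2/K}\le2^{3kH-H^2/K}<2^{-H},\]
where the last step uses $H>4kK$.

For the running time, number the literals of kept clauses in order of appearance, and store the numbers in an array indexed by literals. Whether a clause is dropped depends only on the sequence of numbers of its numbered literals. We store the verdict for each such sequence in a table with $(kq^k+1)^k$ entries, and recompute the table by brute force whenever a clause is kept. This takes $H^{O(k^2)}$ time in total. Apart from that, a clause $C$ costs $O(|C|+1)$ time.
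\end{proof}

\subsection{Solving the Kernel}\label{sec:3cnf}

\begin{reminder}{Theorem~\ref{thm:main}}
For $\rho$ of type $(u,\ell)$, one can decide whether a $k$-CNF $\varphi$ has $\Pr[\varphi]\ge\rho$ in time $O(|\varphi|+B_k(u,\ell+c))$ if $k\ge4$ or $u\ge1$, and in time $O(|\varphi|)+2^{O(\ell)}$ if $k=3$ and $u=0$.
\end{reminder}

\begin{proof}
Let $\rho=2^{-u}\sigma$, let $h_i$ be as in \eqref{eq:h}, and put $H=B_k(u,\ell+c_1)$. These numbers can be computed from their definitions in time $H^{O(k)}$. By \eqref{eq:H} we have $H\ge h_u\ge\max(L^3,u+\ell)$. Compute $\varphi'$ by Lemma~\ref{lem:kernel}. If $\Pr[\varphi]\ge\rho$, then $\Pr[\varphi']\ge\rho$. If $\Pr[\varphi]<\rho$, then $\Pr[\varphi]\le\rho-2^{-H}$ by \eqref{eq:hgap}, and so $\Pr[\varphi']<\rho$. It therefore suffices to solve the problem for $\varphi'$.

{\bf Case 1: $k\ge4$.} We try all assignments to the at most $kH^{2k}$ variables of $\varphi'$. The total time is $O(|\varphi|)+2^{H^{O(k)}}$. Since $k\le H$, Lemma~\ref{lem:B}(i) bounds the second term by $B_k(u,\ell+O(1))$.

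{\bf Case 2: $k=3$.} Here we cannot afford an extra exponential. Put $h_{-1}=\ell$. As $2\sigma>1$, we have $\gamma_3(2\sigma)=2\sigma-1\ge2^{-\ell}$, so \eqref{eq:hgap} also holds for $i=-1$. The following routine decides whether a 3-CNF $F$ has $\Pr[F]\ge2^{-i}\sigma$. We call it with $F=\varphi'$ and $i=u$.

\begin{enumerate}
\item If $i=-1$ or $F$ has an empty clause, return {\bf NO}.
\item Find a maximal set of disjoint clauses in $F$. If it has at least $8(i+1)$ clauses, return {\bf NO}. Otherwise let $V$ be its set of variables.
\item For each literal $\lambda$ over $V$, find a maximal set $S_\lambda$ of disjoint clauses in the link $F_\lambda$. If for some $\lambda$ the link has an empty clause or $|S_\lambda|\ge8(h_{i-1}+2)$, return the answer for $F|_\lambda$ and $i-1$.
\item Otherwise let $X$ consist of $V$ and the variables of all the sets $S_\lambda$. Compute $\Pr[F]$ exactly by trying all assignments to $X$, and compare it with $2^{-i}\sigma$.
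\end{enumerate}

Step 2 is correct by Proposition~\ref{prop:disjoint}. In step 3 we have $\err(\lambda)\le2^{-h_{i-1}-2}$, so the recursive call is correct by Lemma~\ref{lem:literal}. In step 4, each clause contains a literal $\lambda$ over $V$, and also a different variable that occurs in $S_\lambda$. So each assignment to $X$ leaves a 1-CNF, whose probability is easy to compute.

We have $|X|=O((i+1)h_{i-1})$. For $i\ge1$ this gives $2^{|X|}\le h_i^{O(1)}$ by \eqref{eq:h}, and for $i=0$ it gives $2^{|X|}=2^{O(\ell)}\le h_0^{O(1)}$. The total time is thus $O(|\varphi|)+H^{O(1)}$. If $u\ge1$, Lemma~\ref{lem:B}(i) bounds the second term by $B_3(u,\ell+O(1))$. If $u=0$, it is $2^{O(\ell)}$.
\end{proof}

\begin{proof}[Proof of the algorithms in Theorems~\ref{thm:powers} and~\ref{thm:majority}]
The threshold $2^{-u}$ has type $(u,1)$, and $B_k(u,1+c)\le A_k(u+2c+2)$ by Lemma~\ref{lem:B}(iv). This gives the algorithm of Theorem~\ref{thm:powers}.

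In particular, MAJORITY-SAT on $k$-CNFs takes time $O(|\varphi|+A_k(c_2))$ for an absolute constant $c_2\ge3$. Let $\varphi$ have $n$ variables and maximum clause width $k<\alpha(n)$. If $k\ge c_2$, then $A_k(c_2)\le A_k(k)<n\le|\varphi|$. Otherwise $\varphi$ is a $c_2$-CNF, and the additive term is a constant. In both cases the time is $O(|\varphi|)$.
\end{proof}

\section{Formulas Just Below the Threshold}\label{sec:construction}

In this section we prove Theorem~\ref{thm:gap}(b). Fix $\ell\ge1$, and put
\[\theta=\theta_\ell=\frac1{1-2^{-\ell}}\in(1,2],\qquad\text{so that}\qquad\rho_{u,\ell}=2^{-u-1}\theta.\]
On a first reading one may take $\ell=1$ and $\theta=2$.

\begin{lemma}[Adding Probabilities]\label{lem:select}
Let $F_1,\dots,F_m$ be $j$-CNFs, where $j,m\ge1$, and let $x_1,\dots,x_m$ be new variables. Then
\[\Sel(F_1,\dots,F_m)=\bigwedge_{i<i'}(x_i\vee x_{i'})\ \wedge\ \bigwedge_{i=1}^m\ \bigwedge_{C\in F_i}(x_i\vee C)\]
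is a $(j+1)$-CNF with probability $2^{-m}\bigl(1+\sum_i\Pr[F_i]\bigr)$.
\end{lemma}

\begin{proof}
The first group of clauses says that at most one $x_i$ is false. If none is false, the formula holds. If only $x_i$ is false, the formula reduces to $F_i$.
\end{proof}

The next two lemmas are proved together. In both, the construction takes time polynomial in $k$, $m$, $\ell$ and $N$. The upper bound on $s$ serves only to keep the reductions of Section~\ref{sec:hardness} polynomial.

\begin{lemma}\label{lem:near}
Let $k\ge2$, $m\ge1$ and $1\le N\le A_{k-1}^{(m)}(\ell)$. One can construct a $k$-CNF with probability $2^{-m}\theta(1-2^{-s})$, for an integer $s$ with $N\le s\le\max(\ell,2N)$.
\end{lemma}

\begin{lemma}\label{lem:ladder}
Let $k\ge3$, $m\ge0$ and $1\le N\le B_k(m-1,\ell)$. One can construct $(k-1)$-CNFs $F_1,\dots,F_m$ with
\[1+\sum_{i=1}^m\Pr[F_i]=\theta(1-2^{-s}),\]
for an integer $s$ with $N\le s\le\max(\ell,2N)$.
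\end{lemma}

\begin{proof}[Proof of Lemmas~\ref{lem:near} and~\ref{lem:ladder}]
We use induction on $k$.

\emph{Lemma~\ref{lem:near} for $k=2$.} Here $N\le\ell2^m$. Let $r\ge0$ be least with $\ell2^r\ge N$, so that $r\le m$, and put $s=\ell2^r$. On disjoint sets of variables, take $m-r$ unit clauses and, for each $0\le i<r$, a star with $\ell2^i$ clauses. The probability of their conjunction is
\[2^{-m}\prod_{i=0}^{r-1}\bigl(1+2^{-\ell2^i}\bigr)=2^{-m}\,\frac{1-2^{-s}}{1-2^{-\ell}}.\]

\emph{Lemma~\ref{lem:near} for $k-1$ implies Lemma~\ref{lem:ladder} for $k$.} We choose the formulas in turn, maintaining
\begin{equation}\label{eq:invariant}
1+\sum_{a\le i}\Pr[F_a]=\theta(1-2^{-s_i}),\qquad\min\bigl(N,B_k(i-1,\ell)\bigr)\le s_i\le\max(\ell,2N).
\end{equation}
This holds for $i=0$ with $s_0=\ell$. Let $i\ge1$. If $s_{i-1}\ge N$, take $F_i=\bot$ and $s_i=s_{i-1}$. Otherwise put
\[N_i=\min\Bigl(N-s_{i-1},\ A_{k-2}^{(s_{i-1})}(\ell)\Bigr).\]
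Lemma~\ref{lem:near}, with parameters $k-1$, $s_{i-1}$ and $N_i$, gives a $(k-1)$-CNF $F_i$ with probability $2^{-s_{i-1}}\theta(1-2^{-t})$, where $N_i\le t\le\max(\ell,2N_i)$. The identity in \eqref{eq:invariant} then holds with $s_i=s_{i-1}+t$.

Since $s_{i-1}<N$, the invariant gives $s_{i-1}\ge B_k(i-2,\ell)$. By Lemma~\ref{lem:B}(iii), $A_{k-2}^{(s_{i-1})}(\ell)\ge B_k(i-1,\ell)$, and the lower bound on $s_i$ follows. For the upper bound, $\ell\le s_{i-1}<N$ gives
\[s_i\le s_{i-1}+\max\bigl(\ell,2(N-s_{i-1})\bigr)\le2N.\]
At the end we take $s=s_m$.

\emph{Lemma~\ref{lem:ladder} for $k$ implies Lemma~\ref{lem:near} for $k$.} By Lemma~\ref{lem:B}(iii), $A_{k-1}^{(m)}(\ell)\le B_k(m-1,\ell)$. So we can take $\Sel(F_1,\dots,F_m)$.

\emph{Running time.} In one use of Lemma~\ref{lem:ladder}, the recursive calls have positive targets $N_i$ whose sum is at most $N$, and their parameters $s_{i-1}$ are below $N$. So there are at most $N$ calls at each width, and at most $kN$ in all. Each call creates polynomially many clauses of its own. The Ackermann values are needed only up to the cutoff $N$, and the numbers $\min(N,A_j(x))$ for $j\le k$ and $x\le N$ can be tabulated from the recursion in polynomial time.
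\end{proof}

\begin{reminder}{Theorem~\ref{thm:gap}(b)}
$\gamma_k(\rho_{u,\ell})\le2^{-B_k(u,\ell)}$.
\end{reminder}

\begin{proof}
Apply Lemma~\ref{lem:ladder} with $m=u+1$ and $N=B_k(u,\ell)$. Then $\Sel(F_1,\dots,F_{u+1})$ is a $k$-CNF with probability $\rho_{u,\ell}(1-2^{-s})$, where $s\ge B_k(u,\ell)$.
\end{proof}

\begin{remark}[Locality]
Tantau~\cite{Tan22} showed that if a $k$-CNF has probability below $\rho$, then so does a subformula of bounded size. Lemma~\ref{lem:kernel} bounds this size by $B_k(u,\ell+O(1))$ when $k\ge4$ or $u\ge1$. The formula just constructed shows that this is sharp. It misses $\rho_{u,\ell}$ by at most $2^{-u-s}$. By Proposition~\ref{prop:round}, any subformula that is still below $\rho_{u,\ell}$ has at least $B_k(u,\ell)-\ell$ variables.
\end{remark}

\section{Hardness Beyond the Boundary}\label{sec:hardness}

\subsection{A Complete Problem on 2-CNFs}

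Let $\ind(\Gamma)$ be the number of independent sets of a graph $\Gamma$, including the empty set.

\begin{lemma}\label{lem:graphs}
Given a graph $\Gamma$ with $v\ge1$ vertices and an integer $1\le S\le2^v$, it is $\PP$-hard to decide whether $\ind(\Gamma)\ge S$.
\end{lemma}

\begin{proof}
It is $\PP$-complete to decide whether a 3-CNF $G$ has at least $s$ satisfying assignments, given $G$ and $s\ge1$~\cite{Sim75,BDK07}. We may assume that $G$ has $m\ge1$ clauses, none of them empty. Form a graph with a vertex for each clause and each assignment to that clause's variables that satisfies it. Join two vertices if their assignments conflict. This graph has $v_0\le7m$ vertices. Its independent sets have size at most $m$, and those of size $m$ correspond bijectively to the satisfying assignments of $G$.

Obtain $\Gamma$ by replacing each vertex with $v_0+1$ pairwise nonadjacent copies, and put $x=2^{v_0+1}-1$. An independent set of size $j$ gives rise to exactly $x^j$ independent sets of $\Gamma$. The sets with $j<m$ contribute at most $2^{v_0}x^{m-1}<x^m$ in total. So $G$ has at least $s$ satisfying assignments if and only if $\ind(\Gamma)\ge S:=sx^m$. If $S>2^v$, we output a fixed negative instance instead.
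\end{proof}

\begin{lemma}\label{lem:2cnf}
Let $\Gamma$, $v$ and $S$ be as in Lemma~\ref{lem:graphs}, let $\ell\ge1$, and put $N=2v+3$. In time $\poly(v,\ell)$ one can construct a 2-CNF $F$ with more than $N$ variables such that $\ind(\Gamma)\ge S$ if and only if $\Pr[F]\ge2^{-N}\theta_\ell$.
\end{lemma}

\begin{proof}
Let $R=\lceil2^v\theta_\ell\rceil$, so that $2\le R-S+1\le2^{v+1}$. Adding an isolated vertex to a graph doubles its number of independent sets, and adding a vertex adjacent to all others increases that number by one. Following the binary expansion of $R-S+1$, we build a nonempty graph $\Delta$ with $\ind(\Delta)=R-S+1$ and at most $2v+2$ vertices.

Join every vertex of $\Gamma$ to every vertex of $\Delta$. The resulting graph has $\ind(\Gamma)+R-S$ independent sets. These are the satisfying assignments of the 2-CNF with a clause $(\neg a\vee\neg b)$ for each edge $ab$. Add unit clauses on new variables until there are exactly $3v+3$ variables; this does not change the count. Then $\Pr[F]\ge2^{-N}\theta_\ell$ if and only if the count is at least $R$, that is, if and only if $\ind(\Gamma)\ge S$.
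\end{proof}

Note that $N\ge5$ and that $N$ does not depend on $\ell$. We may therefore choose $\ell$ after seeing $N$. Taking $\ell=1$ gives the following.

\begin{corollary}\label{cor:2cnf}
Given a 2-CNF $F$ and an integer $t$, deciding whether $F$ has at least $2^t$ satisfying assignments is $\PP$-complete.
\end{corollary}

\subsection{Raising the Threshold}

One more literal per clause turns a tiny threshold into a large one.

\begin{lemma}\label{lem:raise}
Let $k\ge3$, $u\ge0$, $\ell\ge1$ and $1\le N\le B_k(u-1,\ell)$. Given a $(k-1)$-CNF $F$, one can construct in time $\poly(|F|,N,k,u,\ell)$ a $k$-CNF $\varphi$, containing all variables of $F$, such that
\[\Pr[\varphi]\ge\rho_{u,\ell}\iff\Pr[F]\ge2^{-N}\theta_\ell.\]
\end{lemma}

\begin{proof}
Take $F_1,\dots,F_u$ and $s\ge N$ from Lemma~\ref{lem:ladder}, with $m=u$. Let $F'$ be $F$ together with $s-N$ unit clauses on new variables, and let $\varphi=\Sel(F_1,\dots,F_u,F')$. Then
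\[\Pr[\varphi]=2^{-u-1}\bigl(\theta_\ell(1-2^{-s})+2^{N-s}\Pr[F]\bigr)=\rho_{u,\ell}+2^{N-s-u-1}\bigl(\Pr[F]-2^{-N}\theta_\ell\bigr).\qedhere\]
\end{proof}

For $k\ge4$ and a 2-CNF $F$, we have enough width to do this twice.

\begin{corollary}\label{cor:twice}
If $k\ge4$, $\ell\ge2$ and $F$ is a 2-CNF, then the conclusion of Lemma~\ref{lem:raise} holds for all $1\le N\le B_k(u,\ell-1)$.
\end{corollary}

\begin{proof}
Let $m=\min(N+1,B_k(u-1,\ell))$, so $m\ge2$. We claim that $N\le A_{k-2}^{(m-1)}(\ell)$. This is clear if $m=N+1$. Otherwise $m-1\ge B_k(u-1,\ell-1)$, and Lemma~\ref{lem:B}(iii) gives $A_{k-2}^{(m-1)}(\ell)\ge B_k(u,\ell-1)\ge N$.

By Lemma~\ref{lem:B}(iii) again, $N\le B_{k-1}(m-2,\ell)$. So Lemma~\ref{lem:raise} turns $F$ into an equivalent instance of width $k-1$ with threshold $\rho_{m-1,\ell}=2^{-m}\theta_\ell$. Since $m\le B_k(u-1,\ell)$, a second application turns this into an equivalent instance of width $k$ with threshold $\rho_{u,\ell}$.
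\end{proof}

\subsection{Proofs of the Hardness Theorems}

In each proof we start from an instance $(\Gamma,S)$ of the problem in Lemma~\ref{lem:graphs}, and let $N$ and $F$ be as in Lemma~\ref{lem:2cnf}. All parameters chosen below are $O(N)$, so the constructions take polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
(a) Choose the least $\ell\ge3$ with $N\le B_k(u,\ell-1)$, and apply Corollary~\ref{cor:twice}. By minimality, $B_k(u,\ell-2)\le\max(N,B_k(u,1))$. So the assumed algorithm would decide $(\Gamma,S)$ in polynomial time.

(b) Choose the least $\ell\ge2$ with $N\le B_3(u-1,\ell)$, and apply Lemma~\ref{lem:raise}. Now $B_3(u-1,\ell-1)\le\max(N,B_3(u-1,1))$, and we conclude in the same way.

(c) Take a language in $\PP$ and $\eps>0$ such that the language is not in $\mathsf{DTIME}(2^{n^\eps})$. For some $d$, its inputs of large length $n$ reduce to instances with $N\le n^d$. Choose $a\ge1$ with $d2^{-a}\le\eps/2$, and put $c'=a+1$. Use the reduction from (b). Instances with bounded $N$ are solved directly. For large $N$ we have $\ell>c'$ and $B_3(u-1,\ell-1)<N$. Since $u-1\ge1$, Lemma~\ref{lem:B}(i) gives
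\[B_3(u-1,\ell-c')\le N^{2^{-a}}\le n^{\eps/2}.\]
So $B_3(u,\ell-c')\le2^{n^{\eps/2}}$, and the assumed algorithm would decide the language in time $2^{n^{\eps/2}}\poly(n)$. This is a contradiction.
\end{proof}

\begin{remark}[Width Three and $u\le1$]\label{rem:small-u}
For $k=3$, Theorem~\ref{thm:main} has additive term $2^{O(\ell)}$ when $u=0$ and $2^{O(\ell2^\ell)}$ when $u=1$. Replacing either $O$ by $o$ would let us count the independent sets of a $v$-vertex graph in time $2^{o(v)}$. Indeed, we can search for $S$ by bisection and apply Lemma~\ref{lem:raise} with the least admissible $\ell$, because $N=2v+3$. Such an algorithm would refute the counting version of the Exponential Time Hypothesis~\cite{Cur18}. We record this only as an implication, since a refutation of the decision version of that hypothesis has recently been claimed; see \cite{DL26}.
\end{remark}

\begin{proof}[Proof of hardness in Theorem~\ref{thm:powers}]
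Take $\ell=1$, so that $\rho_{u,1}=2^{-u}$ and $B_k(u-1,1)=A_k(u)$. Choose the least $u$ with $N\le A_k(u)$, and apply Lemma~\ref{lem:raise}. Then $A_k(u-1)<N$, so the assumed algorithm would run in polynomial time.
\end{proof}

\begin{proof}[Proof of hardness in Theorem~\ref{thm:majority}]
Membership in $\PP$ is standard. For hardness take $\ell=1$ and $j=\alpha(N)$. Then $j\ge3$, because $N\ge5$. Since $N\le A_j(j)=B_j(j-1,1)$, Lemma~\ref{lem:raise} with $k=u=j$ gives a $j$-CNF $F'$ such that $\Pr[F']\ge2^{-j}$ if and only if $\ind(\Gamma)\ge S$. Let $C$ be a single clause of width $j$, and let $\varphi=\Sel(C,F')$. Then
\[\Pr[\varphi]=\tfrac14\bigl(1+(1-2^{-j})+\Pr[F']\bigr),\]
which is at least $1/2$ if and only if $\Pr[F']\ge2^{-j}$. The formula $\varphi$ has $n>N$ variables, and its width is $j+1\le\alpha(n)+1$.
\end{proof}

\begin{remark}[Width Exactly $\alpha(n)$]\label{rem:middle}
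Suppose that MAJORITY-SAT with width at most $\alpha(n)$ is either $\PP$-hard or in $\Pclass$. Then every language in $\PP$ can be decided in polynomial time on infinitely many input lengths.

If the problem is $\PP$-hard, take a reduction running in time $m^d$ on inputs of length $m$. Consider the lengths $m=A_k(c_2)$, with $c_2$ as in Section~\ref{sec:algorithm}. For large $k$, Lemma~\ref{lem:A}(iii) gives $m^d\le A_k(k)$. So the reduction outputs $k$-CNFs, and we decide these in time $O(m^d+m)$.

If the problem is in $\Pclass$, suppose that inputs of length $m$ reduce to instances with $N\le m^d$. For each large $j$, take the largest $m$ with $m^d\le A_j(j)$. Add unit clauses to $F$, increasing $N$ by one each time, until $N=A_j(j)<(m+1)^d$. The reduction above then outputs a formula of width $j+1$ with $n>A_j(j)$ variables, so its width is at most $\alpha(n)$.
\end{remark}

\section{Concluding Remarks and Open Problems}\label{sec:conclusion}

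Since $A_4(4)$ is a tower of $65536$ twos, the reduction behind Theorem~\ref{thm:majority} outputs a 5-CNF on every input of conceivable size. A practical worst-case algorithm for MAJORITY-5SAT would therefore be a practical algorithm for $\PP$, up to the polynomial cost of the reduction. Several questions remain.

\begin{itemize}
\item {\bf Individual Thresholds.} Our bounds are sharp for the worst threshold of each type. Other thresholds of the same type can have much larger gaps. Is there a simple description of $\gamma_k(\rho)$ in terms of the binary expansion of $\rho$?

\item {\bf Small Cases.} The construction in the introduction shows that $\gamma_3(1/2)\le2^{-12}$. What are the exact values of $\gamma_3(1/2)$ and $\gamma_4(1/2)$?

\item {\bf The Strict Inequality.} For constant parameters, deciding whether $\Pr[\varphi]>\rho$ is in $\mathsf{NP}$~\cite{AW21,Tan22}. Does it pass from $\mathsf{NP}$ to $\PP$-completeness at the same boundary?
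\end{itemize}

\appendix

\section{Inequalities for the Ackermann Hierarchy}\label{app:ackermann}

\begin{proof}[Proof of Lemma~\ref{lem:A}]
By definition, $A_{j+1}(0)=1$ and $A_{j+1}(x+1)=A_j(A_{j+1}(x))$. This gives (ii).

For (i) we use induction on $j$. Suppose $A_j$ is strictly increasing and $A_j(y)\ge2y$. Then $A_{j+1}(x+1)\ge2A_{j+1}(x)$. So $A_{j+1}$ is strictly increasing, and $A_{j+1}(x)\ge2^x\ge2x$. Moreover,
\[A_{j+1}(x)=A_j(A_{j+1}(x-1))\ge A_j(2^{x-1})\ge A_j(x).\]

For (iii), let $j\ge3$. Then $A_j(x+1)=A_{j-1}(A_j(x))\ge2^{A_j(x)}$. The value $y=A_j(x)$ is either $2$ or at least $4$, so $2^y\ge y^2$. Hence $A_j(2x)\ge A_j(x+1)\ge A_j(x)^2$. For $j=2$ we have $A_2(2x)=A_2(x)^2$.

For (iv), note that $A_1(4)=8$ and $A_{j+1}(4)=A_j(A_{j+1}(3))\ge A_j(8)>A_j(4)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
(i) We have $B_k(0,\ell+1)\ge A_{k-2}(B_k(0,\ell))$, which settles $u=0$. For $u\ge1$, put $y=B_k(u-1,\ell)$, so that $B=A_{k-1}(y)$. By induction on $u$, $B_k(u,\ell+1)\ge A_{k-1}(2y)$. By Lemma~\ref{lem:A}(iii), this is at least $B^2\ge2B$, and at least $2^B$ if $k\ge4$.

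(ii) We have $B\ge A_{k-2}(\ell)$. Apply Lemma~\ref{lem:A}(i) and (iv).

(iii) The first inequality follows from $A_{k-1}(\ell)=A_{k-2}^{(\ell)}(1)\le B_k(0,\ell)$. The second is an equality for $u=0$. For $u\ge1$ we have $B=A_{k-1}(t)=A_{k-2}^{(t)}(1)\le A_{k-2}^{(t)}(\ell)$.

(iv) We have $B_k(-1,1)=1=A_k(0)$ and $B_k(0,1)=2=A_k(1)$. The identity for larger $u$ follows from Lemma~\ref{lem:A}(ii). Finally,
\[B_k(0,\ell)\le A_{k-2}^{(\ell)}(A_{k-1}(\ell))=A_{k-1}(2\ell)\le A_k(2\ell),\]
and applying $A_{k-1}^{(u)}$ to both ends gives $B\le A_k(u+2\ell)$.
\end{proof}

\end{document}
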